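\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal{T}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\hE}{\hat{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\title{Critical Behaviour of Ricci Flow Neckpinch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{center}
    \large Abstract
\end{center}

We determine the threshold of singularity formation for Ricci flow on closed orientable three-manifolds without projective planes, such as $\mathbb{S}^3$. No symmetry or Type-I bound is assumed. Along a generic path of initial metrics, every transition between round extinction and neckpinching, and every jump of the first singular time, occurs at a flow with a single cubic degenerate neckpinch. Such metrics form a $C^1$ hypersurface $\{\eps=0\}$, with a universal scaling law on each side. For $\eps>0$ the flow passes smoothly through a scalar curvature peak asymptotic to $\eps^{-2}$. For $\eps<0$ it pinches off a piece whose volume is asymptotic to a constant multiple of $\eps^2$.

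\section{Introduction}

Consider a solution of Ricci flow
$$\frac{\partial g}{\partial t}=-2Rc[g(t)],\qquad 0\le t<T,$$
on a closed three-manifold, which becomes singular at time $T$. If the initial metric has positive curvature, the flow shrinks to a round point by Hamilton's theorem \cite{Ha82}. If it is a dumbbell with a thin handle, the handle pinches first, as was proven by Angenent and Knopf \cite{AK1,AK2}. Hamilton \cite{Ha95} predicted that a \textit{degenerate neckpinch} appears when one of these metrics is deformed into the other. We study that transition.

In rotational symmetry, Garfinkle and Isenberg \cite{GI1,GI2} observed the critical solutions numerically and found Bryant solitons at their tips. They were guided by Choptuik's discovery \cite{Ch} of a universal critical solution and a power law at the threshold of gravitational collapse. Gu and Zhu \cite{GZ} proved that Type-II singularities occur. Angenent, Isenberg and Knopf \cite{AIK} constructed degenerate neckpinches governed by each Hermite polynomial $h_m$, $m\ge3$. In the converse direction, Mahmoudian \cite{Ma} showed that a Type-I neckpinch with rotation and reflection symmetry has the profile of \cite{AK2}, or has a Hermite profile, or converges faster than any exponential. These results give a list of candidates. They do not say which candidate is met at the threshold, or how nearby flows behave.

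Without symmetry, the high curvature regions are described by the work of Perelman \cite{Pe}, Brendle \cite{Br} and Brendle--Daskalopoulos--Sesum \cite{BDS}, and the flow is stable by the work of Bamler and Kleiner \cite{BK}. Convergence to cylinders has been analyzed by Fang--Li \cite{FL} and Bamler--Lai \cite{BL}. For mean curvature flow, Sun--Xue \cite{SX}, Sz\'ekelyhidi \cite{Sz} and Daniels-Holgate--Hershkovits--Sz\'ekelyhidi \cite{DHS} showed how degenerate singularities can be perturbed away from a single flow. In a family of flows they cannot all be removed.

Here we prove that the threshold is universal. For generic families the critical solution is always the one with $m=3$, and the flows on its two sides obey exact power laws. These laws are the counterpart of Choptuik's for Ricci flow.

\section{Main Results and Outline of The Proof}

\subsection{Statement of The Main Theorems}

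Throughout, $M$ is a closed, connected, orientable three-manifold containing no embedded $\mathbb{RP}^2$. Metrics carry the $C^\infty$ topology. The flow starting from $g$ is $g(t)$, and its first singular time is $T=T(g)$. We call $g$ \textit{round} if $g(t)$ shrinks to a round point. This is an open condition by \cite{Ha82}.

A point $y\in M$ is a \textit{neckpinch point} if $(M,g(t)/(T-t),y)$ converges to the cylinder $\mathbb{S}^2(\sqrt2)\times\mathbb{R}$ as $t\to T$. Two such points are \textit{equivalent} if $\liminf_{t\to T}d_t(y,y')=0$. Let $K$ be the largest sectional curvature and call $\rho=K^{-1/2}$ the \textit{radius}. As in \cite{Ma} we put
$$u=\frac{\rho}{\sqrt{2(T-t)}},\qquad \tau=-\log(T-t),$$
and we let $\sigma$ be the axial coordinate on the limit cylinder.

\begin{thm}\label{types}
If $T(g)<\infty$ and $g$ is not round, then there is a neckpinch point. At each neckpinch point exactly one of the following holds, uniformly for bounded $\sigma$.
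\begin{enumerate}
\item (Nondegenerate) $\;u=1+\frac{\sigma^2-2}{8\tau}+o(\frac1\tau)$.
\item (Cubic) $\;u=1+\frac{\kappa}{12}e^{-\tau/2}(\sigma^3-6\sigma)+o(e^{-\tau/2})$ with $\kappa\ne0$.
\item (Flat) $\;u=1+O(e^{-0.99\tau})$.
\end{enumerate}
\end{thm}

We call cubic and flat points \textit{degenerate}, and set $\kappa=0$ at flat points. At cubic points we orient the axis so that $\kappa>0$. A metric is \textit{critical} if it has exactly one neckpinch point up to equivalence, and this point is cubic. The next two theorems are our main results.

\begin{thm}\label{main}
Let $g_*$ be critical, with singular time $T_*$ and coefficient $\kappa$. There are $\delta>0$ and a $C^1$ function $\eps$ on a neighbourhood of $g_*$, with $\eps(g_*)=0$ and $d\eps\neq0$, such that the following hold. Here $o(1)\to0$ as $g\to g_*$.
\begin{enumerate}
\item If $\eps(g)>0$, then $T(g)>T_*+\delta$ and
$$\max_{M\times[0,T_*+\delta]}R=\frac{1+o(1)}{\eps(g)^2}.$$
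The flows rescaled at the maximum converge to the Bryant soliton.
\item If $\eps(g)=0$, then $g$ is critical and $T(g)=T_*+o(1)$.
\item If $\eps(g)<0$, then $T(g)=T_*+o(1)$, the metric $g$ is not round, and all neckpinch points are nondegenerate. For $t$ close to $T(g)$, the cross-section through any of them cuts off a region of volume
$$(1+o(1))\,\frac{36\pi}{\kappa}\,\eps(g)^2.$$
\end{enumerate}
\end{thm}

\begin{thm}\label{generic}
A residual set of smooth paths $(g_s)_{s\in[0,1]}$ has the following properties. No $g_s$ has a flat point or two inequivalent cubic points. If $s_*$ is a discontinuity of $s\mapsto T(g_s)$, or a boundary point of $\{s: g_s\text{ is round}\}$ in $[0,1]$, then $g_{s_*}$ is critical and $\frac{d}{ds}\eps(g_s)\ne0$ at $s_*$. In particular the peak curvature is asymptotic to $C|s-s_*|^{-2}$ on one side, and the pinched-off volume is asymptotic to $C'|s-s_*|^2$ on the other.
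\end{thm}

\subsection{Remarks About Assumptions}

The condition on $\mathbb{RP}^2$ excludes the $\mathbb{Z}_2$-quotient of the cylinder. On that quotient, as under the reflection symmetry of \cite{Ma}, the cubic mode is absent.

The results concern the first singular time of the critical flow. We do not describe later singularities, and we do not classify flat points. In Theorem \ref{main}, $C^1$ means that $\eps$ is $C^1$ along finite dimensional smooth families and that $d\eps$ is continuous.

Constants may depend on a small neighbourhood of a given initial metric and on an upper bound for time. Before the singular time, the flow depends differentiably on the initial metric. In particular $T$ is lower semicontinuous, and it is continuous at round metrics.

\subsection{Outline of The Proof}

We work with curvature quantities, so no gauge has to be chosen. The eigenvalues of $\mathsf{M}=\frac12Rg-Rc$ are the principal sectional curvatures. Where $K$ is a simple positive eigenvalue with unit eigenvector $e$, we write
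$$\mathsf{M}=K\,e\otimes e+B,\qquad b=\tr B,\qquad P=g-e\otimes e,\qquad A=\nabla e.$$
Our main unknown is the \textit{predicted collapse time}, together with its axial derivatives:
$$\T=t+\tfrac12\rho^2,\qquad \T_j=(\nabla_e)^j\T.$$
On a shrinking cylinder $\T$ is constant and $A=B=0$. Let $\Box=\nabla_t-\Delta$, with Uhlenbeck's time derivative. Let $\Q$ denote any universal expression, homogeneous under scaling, that is at least quadratic in $\nabla\T$, $A$, $B$ and their covariant derivatives.

\begin{lem}\label{eqs}
We have the evolution equations
\begin{gather}
\Box\T_j=\Q\quad(j\ge0),\qquad \Box B=2K(bP-B)+\Q,\nonumber\\
\Box A=2K\big((\tr A)P-PA^{T}P\big)+\Q,\label{system}\\
\Box\frac bK=\frac{2|B|^2}{K}+2|A|^2+2\Big\langle\nabla\frac bK,\nabla\log K\Big\rangle+\text{cubic terms},\label{riccati}
\end{gather}
and the constraints
\begin{gather}
\tr A=2K\T_1+\Q,\qquad K\nabla_ee+P\Div B=0,\nonumber\\
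b=-\nabla_e\tr A+\Div(\nabla_ee)+\Q,\qquad d^\nabla A=0\ \text{ on }e^\perp.\label{constraints}
\end{gather}
As covariant tensors, $\partial_te$ and $\partial_tP+2KP$ are linear in $(\nabla A,B)$ up to $\Q$.
\end{lem}
\begin{proof}
We have $\Box\mathsf{M}=2\mathsf{M}^2+2\mathsf{M}^\#$, where $\mathsf{M}^\#=(\det B)\,e\otimes e+K(bP-B)$. Applying $\Box$ to $(\mathsf{M}-K)e=0$ gives
\begin{gather*}
\Box K=2K^2+2\det B-2\langle(K-B)\nabla_ke,\nabla_ke\rangle,\\
\Box e=|A|^2e+2(K-B)^{-1}P(\nabla_kK-\nabla_kB)\nabla_ke.
\end{gather*}
The equations for $\T$, $B$, $b/K$, $e$ and $P$ follow. For $\T_j$ and $A$ we use that $\Box\nabla f=\nabla\Box f$ for functions, and $\Box\nabla e=\nabla\Box e+2Rm(\nabla e)$. The first two constraints are the components of $\Div\mathsf{M}=0$. The last two are components of the Ricci identity for $e$.
\end{proof}

In Sections \ref{apriori} and \ref{asympt} we reduce the flow on a neck to differential inequalities for three Gaussian averages. This follows the method of Filippas and Kohn \cite{FK}, which was adapted to Ricci flow in \cite{Ma} and, in a harmonic map gauge, in \cite{BL}. We find that $\T$ is approximated by a caloric polynomial. We also find that a point where $\T$ has slope $m$ ends up in a Bryant cap of curvature $m^{-2}$.

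In Section \ref{compare} we show that a perturbation of a cubic point changes the polynomial $\kappa x^3/6$ into $\kappa x^3/6+\eps x$. For $\eps>0$ its least slope is $\eps$, and for $\eps<0$ it has a local minimum. This gives Theorem \ref{main} in Section \ref{critical}. Section \ref{paths} proves Theorem \ref{generic} by a covering argument. The longest estimate is postponed to the Appendix.

\section{Apriori Estimates}\label{apriori}

\subsection{Necks}

We use the following known results.

\textbf{(A)} \cite{Pe,Br,BDS} If we rescale a sequence of our flows at points where the curvature tends to infinity, a subsequence converges smoothly to the round cylinder, the Bryant soliton, or a compact solution of positive sectional curvature. In particular $|\nabla^kRm|\le C_k\rho^{-2-k}$ where $\rho$ is small.

\textbf{(B)} \cite[Lemma 8.3]{Pe} If $\rho(y,t)$ is small, then $\Box\, d_t(\cdot,y)\ge-C/\rho(y,t)$ in the barrier sense outside $B_t(y,\rho(y,t))$. If $\rho(z,t)$ is also small, then $\frac{d}{dt}d_t(y,z)\ge-C/\rho(y,t)-C/\rho(z,t)$.

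Call $(y,t)$ a \textit{$\delta$-neck} if $\rho\le\delta$ and $|B|\le\delta K$ there. The cylinder is the only limit in (A) with a zero sectional curvature. So for small $\delta$ the flow is nearly cylindrical around a $\delta$-neck, and $\partial_t\rho^2$ is close to $-2$. By (B), equivalent neckpinch points satisfy $d_t(y,y')\le C\sqrt{T-t}$.

We will use one observation several times. \textit{If a point of a limit in (A) satisfies $|B|\le\delta K$ until its curvature blows up, then the limit is the cylinder.} Indeed, the Bryant soliton has bounded curvature, and the compact solutions become round.

\begin{lem}\label{back}
For every small $\delta$ there is $\delta'\in(0,\delta)$ such that if $(y,t_1)$ is a $\delta'$-neck, then $y$ is a $\delta$-neck at all earlier times, back to the moment when $\rho(y,t)=\delta'$.
\end{lem}
\begin{proof}
Take counterexamples with $\delta'\to0$ and rescale at the last time before $t_1$ at which $|B|=\delta K$. If the rescaled radius at $t_1$ stays positive, then $B=0$ somewhere on the limit. Otherwise the observation applies. In both cases the limit is the cylinder, which contradicts $|B|=\delta K$.
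\end{proof}

We fix a small $\delta_0$. From now on a \textit{neck} is a $\delta_0$-neck, and a \textit{fine neck} is a $\delta_0'$-neck. Suppose $g_i\to g$, and $(y_i,t_i)$ are fine necks of $g_i$ with $\rho\to0$ and $t_i\to T(g)$. By Lemma \ref{back} and the observation, every limit point of $y_i$ is a neckpinch point of $g$.

If no compact limits occur in (A), every point of large curvature is within bounded rescaled distance of a fine neck of comparable radius. This proves the first assertion of Theorem \ref{types}.

\subsection{A Growth Estimate}

Let $y$ be a neck during a time interval. We use $r=\rho(y,t)$ as the time variable, so that $r$ decreases. Set
\begin{gather*}
U=\Big(\frac{\T-\T(y,t)}{r^2},\ rA,\ r^2B\Big),\qquad w=1+\frac{d_t(\cdot,y)}{r},\\
D=\min\{|U|,\tfrac1{10}\},\qquad E(r)=\sup_M\frac{D}{w^N}.
\end{gather*}
Here $D=\frac1{10}$ where $U$ is undefined, and $N$ is a large number fixed in Section \ref{compare}. By the choice of $\delta_0$, $E$ is as small as we like. We write $|F|_k=\sum_{i\le k}r^i|\nabla^iF|$.

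\begin{lem}\label{growth}
There is $C_0$, independent of $N$, such that for $r\le r_0$
$$D\le CE(r_0)\Big(\frac{r_0}{r}\Big)^{C_0}\Big(1+\frac{d_t(\cdot,y)}{r_0}\Big)^N.$$
\end{lem}
\begin{proof}
Let $t_0$ correspond to $r_0$, and put $T_0=\T(y,t_0)$ and $\bar r^2=2(T_0-t)$. Define $\bar U$ like $U$, with $T_0$ and $\bar r$ in place of $\T(y,t)$ and $r$. Where $|\bar U|\le\frac15$, (A) lets us read \eqref{system} as a linear parabolic system for $\bar U$, whose coefficients are smooth and bounded at scale $\bar r$. So $\Box|\bar U|^2\le C\bar r^{-2}|\bar U|^2$ there. Let $Z$ be a smooth increasing function of $|\bar U|^2$ that equals $|\bar U|^2$ for $|\bar U|\le\frac1{10}$ and is constant for $|\bar U|\ge\frac15$. Then $\Box Z\le2C_0\bar r^{-2}Z$ on all of $M$.

By (B), $\tilde d=d_t(\cdot,y)+C_1(r_0-r)$ satisfies $\Box\tilde d\ge0$ where $d_t\ge r$. Take an increasing $f$ that is constant on $[0,C_1+1]$, is comparable to $(1+\cdot)^{2N}$, and has $f''\le Cf$. The maximum principle gives
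$$Z\le CE(r_0)^2(r_0/\bar r)^{2C_0}e^{C(t-t_0)/r_0^2}f(\tilde d/r_0).$$
At $y$ this controls $\T(y,t)-T_0$. The lemma follows as long as $E(r_0)(r_0/r)^{C_0}$ is small, and afterwards it is trivial.
\end{proof}

\subsection{Gaussian Averages}

For $\gamma\in\{-\frac12,\frac34,\frac32,1.99\}$ and a starting radius $r_0$, let
$$\hE(r)=\sup_{r\le r'\le r_0}(r/r')^\gamma E(r').$$
Suppose that $\hE$ is small and $r\le r_0/2$. The region $w\le\hE^{-1/2N}$ is a tube of nearly cylindrical pieces. If it closes up, we pass to its cyclic cover. Interior estimates for the linear system above give $|U|_k\le C_k\hE w^N$ there, and $|\partial_t\T(y,t)|\le C\hE$.

Since $|de|\le2|A|$, the Poincar\'e lemma on the pieces and a partition of unity give a function $x$ with
$$x(y)=0,\qquad |dx-e|_k\le C_k\hE w^N.$$
By Lemmas \ref{eqs} and \ref{growth}, the same $x$ serves until the radius has halved. Let $\langle f\rangle$ be the average of $f$ with respect to $G\,dvol$, where $G=r^{-3}e^{-x^2/2r^2}$ is cut off smoothly near the ends of the tube.

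On the cylinder, $G$ solves the conjugate heat equation. Here it does so up to $O(\hE w^{N+3}r^{-2}G)$ and a cut-off error smaller than any power of $\hE$. Another choice of $x$ changes $G$ by $O(\hE w^{N+3}G)$. Hence for $r/2\le r'\le r$ and any constant $c$,
\begin{equation}\label{avg}
\Big|\langle f\rangle(r')-\langle f\rangle(r)-\int\langle\Box f\rangle\,dt\Big|\le C\hE(r)\sup\frac{|f-c|}{w^{N+1}}.
\end{equation}
Put $a_j=\langle\T_j\rangle$ for $j=1,2,3$. By \eqref{system} and \eqref{avg},
\begin{equation}\label{ode}
|a_j|\le Cr^{2-j}\hE,\qquad |a_j(r')-a_j(r)|\le Cr^{2-j}\hE(r)^2\quad(r/2\le r'\le r).
\end{equation}
The choices made affect $a_j$ only by $O(r^{2-j}\hE^2)$.

\section{Asymptotic Analysis of The Profile}\label{asympt}

\subsection{The Linear Limit}

\begin{prop}\label{limit}
Consider a sequence of necks $y_i$ and radii $r_i$, with $\hE(r_i)\le C\eta_i\to0$ and $r_0/r_i\to\infty$. Rescale lengths by $r_i^{-1}$. Along a subsequence the flows converge to the cylinder with $r^2=-2t$, and for suitable constants $c_i$ the rescaled quantities satisfy
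$$\frac{\T-c_i}{\eta_i}\to\varphi(x,t),\qquad \frac{A}{\eta_i}\to\frac{\varphi_x}{r^2}P,\qquad \frac{B}{\eta_i}\to-\frac{\varphi_{xx}}{r^2}P.$$
Here $\varphi$ is a polynomial with $\varphi_t=\varphi_{xx}$, of degree less than $\gamma+2$ in $x$. The convergence is locally smooth for all $t<0$ at which the flows exist.
\end{prop}

We then say that the sequence has \textit{profile} $\varphi$ with \textit{amplitude} $\eta_i$ at $(y_i,r_i)$. Note that $a_j(r_i)/(\eta_ir_i^{2-j})\to\partial_x^j\varphi(0,0)$.

\begin{proof}
Interior estimates and Lemma \ref{growth} give limits, which we call $\varphi$, $A$, $B$. They solve \eqref{system} and \eqref{constraints} with $\Q=0$ and $K=r^{-2}$. For $r\ge1$ they satisfy $r^{-2}|\varphi|+r|A|+r^2|B|\le Cr^\gamma w^N$.

Let $A^\circ$ and $B^\circ$ be the symmetric trace-free parts on $e^\perp$. They solve $\Box F=-2r^{-2}F$, so $|F|/r^2$ is a subsolution of the heat equation. Its Gaussian averages tend to zero as $t\to-\infty$. Thus $A^\circ=B^\circ=0$.

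Now let $f$ be a heat solution on the cylinder with $|f|\le Cr^\alpha w^N$ for $r\geq1$. Its component along a spherical harmonic of degree $l$ is $r^{l(l+1)}$ times a heat solution on $\mathbb{R}$. That solution is a polynomial of degree at most $\alpha-l(l+1)$. Since $\gamma<2$, the heat solution $r^2b$ depends only on $(x,t)$, and $\varphi$ has only components with $l\le1$.

To exclude $l=1$, consider a level sphere $\Sigma$ of $x$ before taking the limit. Its normal is $e+O(\eta_i)$ and its second fundamental form is $O(\eta_i)$. So its Gauss curvature is $K_\Sigma=K+O(\eta_i^2)$ in $C^1$. The Kazdan--Warner identity $\int_\Sigma X(K_\Sigma)=0$ holds for all conformal vector fields $X$. Dividing by $\eta_i$ and passing to the limit gives $\int_{\mathbb{S}^2}X(\varphi)=0$. Hence $\varphi=\varphi(x,t)$.

The constraints now give $\nabla_ee=0$, $\tr A=2r^{-2}\varphi_x$ and $b=-2r^{-2}\varphi_{xx}$. They also show that the antisymmetric part of $A$ is constant on each sphere. It vanishes because $\int_\Sigma de=0$.
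\end{proof}

\begin{prop}\label{reduce}
Let $S=\sum_{1\le j<\gamma+2}r^{j-2}|a_j|$. If $\hE$ is small on $[r,r_0]$, then
$$\hE(r)\le C\sup_{r\le r'\le r_0/2}(r/r')^\gamma S(r')+C(r/r_0)^\gamma E(r_0).$$
\end{prop}
\begin{proof}
By Lemma \ref{growth} it is enough to show $E\le CS+\frac12\hE$ when $r_0/r$ is large. If this fails, Proposition \ref{limit} with $\eta_i=\hE(r_i)$ gives a constant profile. So $D/\eta_i\to0$ where $w$ is bounded. Where $w\ge\Lambda$, Lemma \ref{growth} applied from the radius $\Lambda r_i$ gives $D/w^N\le C\Lambda^{\gamma+C_0-N}\eta_i$. For $N\ge C_0+3$ we obtain $E(r_i)=o(\eta_i)$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{types}}

Let $y$ be a neckpinch point. By Lemma \ref{back}, for small $\eta$ there is a uniform $r_0$ with $E\le\eta$ on $(0,r_0]$. Also $E\to0$. Take $\gamma=\frac34$.

\textit{The unstable mode.} Fix $r$ and let $Y=\sup_{r'\le r}(r'/r)^{1/2}\hE(r')$. We sum \eqref{ode} over dyadic scales, from $0$ for $a_1$ and from $r$ for $a_2$. For $r'\le r$ this gives
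$$|a_1(r')|/r'\le C\eta Y(r/r')^{1/2},\qquad |a_2(r')|\le C\hE(r)+C\eta Y(r/r')^{1/2}.$$
Proposition \ref{reduce} then gives $Y\le C\hE(r)$, and so $|a_1|/r\le C\eta\hE$. Here $\eta$ can be replaced by $\sup_{r'\le r}\hE$, which tends to zero. Absorbing $a_1$ in Proposition \ref{reduce}, we get $\hE\le CH$, where
$$H(r)=\max\Big\{\sup_{r\le r'\le r_0/2}(r/r')^{3/4}|a_2(r')|,\ \eta(r/r_0)^{3/4}\Big\}.$$

\textit{The neutral case.} Suppose $|a_2|\ge H/2$ at some radius. By \eqref{ode}, $a_2$ changes by a factor $1+O(\eta)$ while $r$ halves. So the same inequality holds at half that radius, and by induction $\hE\le C|a_2|$ from then on. Every profile with amplitude $|a_2|$ is therefore $\pm(x^2/2+t)$, with the sign of $a_2$.

It follows that $n=\langle b/K\rangle=-(2+o(1))a_2$. We apply \eqref{avg} to \eqref{riccati} with $c=-2a_2$. The first two terms on the right of \eqref{riccati} each have average $(4+o(1))a_2^2/r^2$, and the others are negligible. Thus
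$$n(r/2)-n(r)=(8\log2+o(1))\,a_2^2.$$
Since $n\to0$, we conclude that $a_2>0$ and $a_2=(1+o(1))/2\tau$. Integrating $\partial_t\T(y,t)=(1+o(1))a_2$ back from $T$, and using $u^2=1+(\T-T)/(T-t)$, gives case 1.

\textit{The degenerate case.} Otherwise $H=\eta(r/r_0)^{3/4}$ for all $r$. Summing \eqref{ode} from $0$ gives $|a_1|/r+|a_2|=O(r^{3/2})$, and shows that $a_3$ has a limit $\kappa$. Proposition \ref{reduce} with $\gamma=1.99$ and another use of \eqref{ode} give
\begin{equation}\label{deg}
E\le Cr,\qquad a_1=O(r^3),\qquad a_2=O(r^2),\qquad a_3=\kappa+O(r).
\end{equation}
So the profile with amplitude $r$ is $\kappa(x^3/6+xt)$. For $\kappa\ne0$ this is case 2. For $\kappa=0$, one more round gives
\begin{equation}\label{flat}
E\le Cr^{1.99},\qquad a_2=O(r^{3.98}),
\end{equation}
which implies case 3. \qed

The constants in \eqref{deg} and \eqref{flat} are uniform. Hence $\kappa$ depends continuously on $(g,y,T)$ among degenerate points.

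\subsection{From Necks to Caps}

\begin{lem}\label{track}
Suppose a sequence has profile $\varphi$ with amplitude $\eta_i$ at $(y_i,r_i)$. Let $z_i\in M$ converge to the axial position $\xi$, and put $m_i=\eta_ir_i$. There is $\Lambda$, locally uniform in $\xi$, such that the following hold for large $i$.
\begin{enumerate}
\item[(a)] As long as the flow exists and $\rho(z_i,t)\ge\Lambda m_i$, the point $z_i$ is a neck, with $E\le Cm_i/\rho$. Once also $\rho=o(r_i)$, we have
$$\T(z_i,t)=c_i+\eta_ir_i^2\big(\varphi(\xi,0)+o(1)\big),$$
with $c_i$ independent of $z_i$.
\item[(b)] Suppose that $\varphi_x(\xi,0)\ne0$ and that the radius of $z_i$ reaches $\Lambda m_i$. Rescale lengths by $m_i^{-1}$ at that moment. Then every limit is either compact, or is the Bryant soliton with maximal scalar curvature $\varphi_x(\xi,0)^{-2}$. Its cap lies on the side towards which $\varphi(\cdot,0)$ decreases.
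\item[(c)] In the situation of (b), $z_i$ does not remain a neck until its radius is $o(m_i)$. Points $z_i'$ at a position $\xi'\ne\xi$ on the side of the cap cannot have remained necks until the moment in (b).
\end{enumerate}
\end{lem}
\begin{proof}
(a) Take $z_i$ as the base point, $\gamma=-\frac12$ and $r_0=2r_i$. Then $E(r_0)\le C\eta_i$ and $a_1(r_i)=(\varphi_x(\xi,0)+o(1))m_i$. As long as $|a_1-a_1(r_i)|\le m_i$ and $r\ge\Lambda m_i$, Proposition \ref{reduce} and \eqref{ode} give
$$\hE\le Cm_i/r,\qquad |a_1-a_1(r_i)|\le Cm_i^2/r.$$
For large $\Lambda$ this improves the assumption, so the bounds persist. Since $|\partial_t\T|\le Cm_i/r$, the total change of $\T(z_i,\cdot)$ after the radius $\mu r_i$ is at most $C\mu\eta_ir_i^2$. Letting $\mu\to0$ gives the formula.

(b) For $\gamma=-\frac12$ all profiles are linear. So $(\T_1(z_i,t)-a_1)/m_i$ is small when $r/m_i$ and $r_i/r$ are large. On the limit, therefore, $\T_1\to\varphi_x(\xi,0)$ at the base point as $t\to-\infty$. This excludes the cylinder. On a Bryant soliton with potential $f$ increasing outwards, $\partial_t(\rho^2/2)=-\langle\nabla f,\nabla\T\rangle$. At infinity the left side tends to $-1$ and $|\nabla f|^2\to\max R$. So $\nabla\T$ points outwards there, and $|\nabla\T|\to(\max R)^{-1/2}$.

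(c) The first assertion follows from the observation before Lemma \ref{back}. For the second, the distance between $z_i$ and $z'_i$ is about $|\xi-\xi'|r_i$ when their radii are $\mu r_i$. By (B) it later decreases by at most $C\mu r_i$. So the cross-section through $z_i$ never meets $z_i'$. Then $z_i'$ lies in the cap, or the limit is compact. In both cases $d_t(z_i,z_i')=O(m_i)=o(r_i)$, a contradiction.
\end{proof}

\begin{cor}\label{persist}
If $\xi_-<\xi_+$ and $\varphi_x(\xi_-,0)<0<\varphi_x(\xi_+,0)$, then for large $i$ the flow becomes singular before the point at $\xi_-$ or the point at $\xi_+$ reaches the radius $\Lambda m_i$. Consequently, if $g$ has a nondegenerate point, then $T$ is continuous at $g$ and no metric near $g$ is round.
\end{cor}
\begin{proof}
Apply Lemma \ref{track}(c) to whichever point reaches that radius first. If $g$ has a nondegenerate point $y$ and $g_i\to g$, then $g_i$ has profile $x^2/2+t$ at $(y,r_i)$, provided $r_i\to0$ slowly enough.
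\end{proof}

\section{Perturbations of a Degenerate Neckpinch}\label{compare}

Let $\tilde\rho=(|Rm|+1)^{-1/2}$. We use the strong stability theorem of Bamler and Kleiner in the following special case.

\textbf{(C)} \cite[Theorem 1.7]{BK} There is $q>2$ with the following property. Let $g(t)$, $g'(t)$ be flows on $M$ on a bounded time interval, both satisfying the canonical neighbourhood assumption below a fixed scale. Suppose $|g'-g|\le\varsigma\tilde\rho^{-q}$ initially, with $\varsigma$ small. Then there are diffeomorphisms $\phi_t$, defined where $\varsigma\tilde\rho^{-q}\le C^{-1}$ and initially the identity, such that $\phi_t^*g'$ solves the Ricci--DeTurck equation with background $g$ and $|\phi_t^*g'-g|\le C\varsigma\tilde\rho^{-q}$.

We now fix $\theta=\frac1{100(C_0+2)}$ and $N\ge(q+2)/\theta$. Let $y$ be a degenerate point of $g$, and let
$$\PP=\{(z,t):d_t(z,y)\le r^{1-\theta}\}.$$
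Apply Lemma \ref{growth} from the radius $r^{1-\theta}$. On $\PP$, and on the region of twice its width, it gives
\begin{equation}\label{onP}
|U|_k\le C_kr^{0.99},\qquad\text{and}\qquad |U|_k\le C_kr^{1.98}\ \text{ if $y$ is flat.}
\end{equation}
For a second flow $g'$ on $M$, write $[F]=F'-F$ for the difference of corresponding covariant tensors, and set
$$W=\big(r^{-2}[\T],\ r[A],\ r^2[B],\ [e],\ [P]\big).$$

\begin{prop}\label{diff}
There are $k$, $C$ and $\bar r$ with the following property. Let $r_*=r(t_*)\le\bar r$. Let $g'(t)$, $t\ge t_*$, be a flow with the same canonical neighbourhood constants as those in (A). Suppose that at time $t_*$
$$\tilde\rho^{\,i}|\nabla^i(g'-g)|\le\lambda(r_*/\tilde\rho)^q\qquad(i\le k+10),$$
where $\lambda$ is small depending on $r_*$. Then $y$ remains a neck of $g'$ as long as $g'$ exists and the radius of $y$ is at least $\sqrt\lambda$.

Let $r_1=r(t_1)\in[\sqrt\lambda,r_*/4]$ be a radius that $y$ attains under $g'$, at time $t_1+c$. Then $|c|\le C\lambda r_*^2$. After replacing $g'(t)$ by $g'(t+c)$, we have on $\PP\cap\{r_1\le r\le r_*/2\}$
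\begin{gather}
|W|_{10}\le C\lambda(r_*/r)^{1.02}w^{N+1},\label{West}\\
\big|[\T_j]-[\T_j](y,t_1)\big|_2\le C\lambda r_*^{2-j}(r/r_*)^{1/2}w^{2N+3}\label{Test}
\end{gather}
for $j=1$. If $y$ is flat and $r_1\ge\lambda^{0.35}$, then \eqref{Test} also holds for $j=2$.
\end{prop}

The proof is in the Appendix. For perturbations of the initial metric we fix $t_*$. The hypothesis then holds with $\lambda=\|g'-g\|$, where $\|\cdot\|$ is a multiple of a sufficiently high $C^m$ norm. A dot will denote the variation along the linearized Ricci flow with initial value $v$.

\begin{cor}\label{functionals}
The limits
$$\ell_0(v)=\lim_{t\to T}\dot\T(y,t),\qquad \ell_j(v)=\lim_{t\to T}\big(\dot\T_j+\ell_0(v)\,\partial_t\T_j\big)(y,t)$$
exist for $j=1$, and also for $j=2$ if $y$ is flat. They are bounded linear functionals, agree at equivalent points, and depend continuously on $(g,y,T)$. As $\lambda,r_1\to0$ in Proposition \ref{diff},
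\begin{equation}\label{firstorder}
c=\ell_0(g'-g)+o(\lambda),\qquad [\T_j](y,t_1)=\ell_j(g'-g)+o(\lambda).
\end{equation}
\end{cor}
\begin{proof}
Let the size of the perturbation tend to zero with $t_1$ fixed, and let $\dot c$ be the variation of $c$. Since $\partial_t\T(y,t)=O(r)$, \eqref{West} gives $|\dot\T(y,t)-\dot c|\le Cr^{0.98}\|v\|$ for $t\le t_1$. So $\ell_0$ exists, and $\dot c\to\ell_0$ as $t_1\to T$. Then \eqref{Test} shows that $\ell_j$ exists and is approached at the rate $r^{1/2}$. These bounds hold wherever $w$ is bounded, and are uniform in $(g,y,T)$. Up to an arbitrarily small error, each remaining assertion can therefore be checked at a fixed time before $T$. There it follows from differentiable dependence on the initial metric.
\end{proof}

The next lemma uses the density of the range of the linearized flow, a familiar device in genericity arguments (compare \cite{SX,Sz}).

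\begin{lem}\label{indep}
The functionals of Corollary \ref{functionals}, taken at one degenerate point or at two inequivalent degenerate points, are linearly independent.
\end{lem}
\begin{proof}
The functionals are also defined, and continuous, on linearized solutions that start at a time $t_*$ close to $T$. Start with $\psi(x/r_*)P$ near one of the points, where $\psi\in C_c^\infty(\mathbb{R})$, and let $r_*\to0$. By (C) and \eqref{system}, $r_*^{-2}\dot\T$ converges after rescaling to the bounded heat solution $f$ with $f(\cdot,-\frac12)=\psi/2$. Near the other point it converges to zero. The constants in Proposition \ref{diff} do not depend on $r_*$, so $r_*^{j-2}\ell_j\to\partial_x^jf(0,0)$. These values can be prescribed by the choice of $\psi$. Hence the functionals are independent on data at time $t_*$.

Solutions of the Lichnerowicz heat equation on $[0,t_*]$ have dense values at $t_*$ in $C^\infty$. This follows by duality from backward uniqueness for the adjoint system. Such a solution differs from a linearized Ricci flow by $\mathcal{L}_{X(t)}g(t)$, and $\mathcal{L}_{X(t_*)}g(t)$ is itself a linearized Ricci flow. So linearized Ricci flows starting at time $0$ also have dense values at $t_*$.
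\end{proof}

\begin{cor}\label{unfold}
Let $y_i$ be degenerate points of $g_i$, with $(g_i,y_i,T(g_i))$ converging to a degenerate point with coefficient $\kappa$. Let $\|g_i'-g_i\|\le r_i^2\to0$ and $\ell_1(g_i'-g_i)/r_i^2\to\bar\eps$. If $g_i'$ exists until $y_i$ has radius $r_i$, then $g'_i$ has the profile
\begin{equation}\label{cubic}
\varphi=\kappa\Big(\frac{x^3}6+xt\Big)+\bar\eps x
\end{equation}
with amplitude $r_i$ at $(y_i,r_i)$.
\end{cor}
\begin{proof}
By \eqref{deg} and \eqref{Test}, $|\T_1'|_2\le Cr^2w^{2N+3}$ on $\PP$ for $r\ge r_i$. Proposition \ref{reduce} with $\gamma=\frac32$ gives $\hE'\le Cr$, so a profile exists along any subsequence. Its $x$-derivative is determined by \eqref{deg}, \eqref{Test} and \eqref{firstorder}.
\end{proof}

\section{The Critical Case}\label{critical}

We now prove Theorem \ref{main}. Apply Lemma \ref{track}(c) to the profile of $g_*$, with $\xi=1$ and $\xi'=0$. It shows that some point has bounded curvature up to $T_*$. Since $|\partial_tR|\le C(R^2+1)$ at points of large curvature, the same holds for nearby flows on $[0,T_*+\delta]$, as long as they exist. So no compact limits occur in this section.

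Let $\mathcal{S}$ be the set of $g$ near $g_*$ that have $T(g)\le T_*+\delta$ and a degenerate point. The number $\delta$ is fixed in Step 2.

\textbf{Step 1: Locating the small necks.} Let $g_i,g_i'\to g_*$ and $\lambda_i=\|g_i'-g_i\|$. Suppose $g_i$ has a degenerate point $y_i$ and $T(g_i)\to T_*$. Let $(z_i,t_i)$ be fine necks of $g_i'$ with radii $\rho_i\to0$ and $t_i\to T_*$. Both $y_i$ and $z_i$ subconverge to neckpinch points of $g_*$, and these are equivalent.

Fix a large $L$. Follow $y_i$ under $g_i'$ until the first moment when
$$d_t(z_i,y_i)=L\rho(y_i,t),\qquad\text{or}\quad\rho(y_i,t)^2=\lambda_i,\qquad\text{or}\quad t=t_i.$$
Let $r_i$ be its radius then. We have $r_i\to0$. Along a subsequence $g_i'$ has the profile \eqref{cubic}, and $z_i$ has a limit position $\xi$. Since $z_i$ remains a neck until $t_i$, we have $t_i\le T(g_i)+Cr_i^2$.

In the first case $|\xi|\ge L/2$, so $\varphi_x(\xi,0)=\kappa\xi^2/2+\bar\eps>0$. In the third case $\rho_i$ is comparable to $r_i$. Lemma \ref{track}(c) therefore shows that along a subsequence
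\begin{equation}\label{alt}
\text{either}\quad\rho_i\ge C^{-1}r_i^2,\qquad\text{or}\quad r_i^2=\lambda_i\ \text{ and }\ \varphi_x(\xi,0)=0.
\end{equation}

\textbf{Step 2: First consequences.} Take $g_i=g_*$ in Step 1. Arguing by contradiction, we find $\delta>0$ such that for $g'$ near $g_*$, every fine neck with $\rho\le\delta$ and $t\le T_*+\delta$ satisfies
$$t-T_*\le C(\rho+\|g'-g_*\|).$$
Thus $\rho_i\to0$ and $t_i\le T_*+\delta$ force $t_i\to T_*$. In particular $T(g')\le T_*+\delta$ implies $T(g')=T_*+o(1)$.

Next take $g_i'=g_i\in\mathcal{S}$, and let $z_i$ be a neckpinch point not equivalent to $y_i$. For $t_i$ close enough to $T(g_i)$, the first case occurs with $\rho_i\ll r_i^2$. This contradicts \eqref{alt}. By the continuity of $\kappa$, all metrics in $\mathcal{S}$ near $g_*$ are therefore critical. We write $\ell^g$ for the functional $\ell_1$ of such a metric.

Finally take distinct $g_i,g_i'\in\mathcal{S}$, let $z_i$ be the degenerate point of $g_i'$, and choose $\rho_i\ll\lambda_i$. Then $r_i^2=\lambda_i$ by \eqref{alt}. By \eqref{deg} we have $\varphi_x=\varphi_{xx}=0$ at $(\xi,0)$, so $\bar\eps=0$. Hence
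\begin{equation}\label{cone}
\ell^g(g'-g)=o(\|g'-g\|)\qquad\text{as }g,g'\to g_*\text{ in }\mathcal{S}.
\end{equation}

In the next two steps $g_i\in\mathcal{S}$ and $\eps_i=\ell^{g_i}(g_i'-g_i)$, and $\eps_i/\lambda_i$ has a nonzero limit.

\textbf{Step 3: The case $\eps_i>0$.} The second alternative in \eqref{alt} is now impossible. So all fine necks have $\rho\ge C^{-1}\lambda_i$ up to time $T_*+\delta$. The curvature is bounded there, and $T(g_i')>T_*+\delta$.

Apply Lemma \ref{track}(b) with $r_i^2=\lambda_i$ and $\xi=0$. It produces a Bryant cap whose maximal scalar curvature is $(1+o(1))\eps_i^{-2}$.

Conversely, take points with $R\ge\frac12\eps_i^{-2}$ and nearby fine necks $z_i$ of comparable radius. By \eqref{alt}, the numbers $\rho_i$, $r_i^2$ and $\eps_i$ are comparable. So these points lie in the Bryant limit that Lemma \ref{track}(b) attaches to $z_i$. Since $r_i^2\varphi_x(\xi,0)\ge(1-o(1))\eps_i$, they satisfy $R\le(1+o(1))\eps_i^{-2}$.

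\textbf{Step 4: The case $\eps_i<0$.} By \eqref{alt}, the flow $g_i'$ exists until $y_i$ has radius $r_i=\sqrt{\lambda_i}$. The function $\varphi(\cdot,0)$ has a local minimum at $\xi_0=\sqrt{2|\bar\eps|/\kappa}$ and a local maximum at $-\xi_0$. Corollary \ref{persist} with $\xi_\pm$ close to $\xi_0$, and Lemma \ref{track}(a), give
$$T(g_i')\le c_i+r_i^3\big(\varphi(\xi_0,0)+o(1)\big).$$
By \eqref{alt}, every neckpinch point has position $\pm\xi_0$. Lemma \ref{track}(a) applied to it gives $T(g_i')\ge c_i+r_i^3(\varphi(\pm\xi_0,0)+o(1))$. So the position is $\xi_0$, and equality holds above.

Let $p(\xi)=\varphi(\xi,0)-\varphi(\xi_0,0)=\frac\kappa6(\xi-\xi_0)^2(\xi+2\xi_0)$. By Lemma \ref{track}(a), a point at position $\xi\in(-2\xi_0,\xi_0)$ has
$$\rho^2=2r_i^3\big(p(\xi)+o(1)\big)\qquad\text{at time }T(g_i').$$
At such a point, $\partial_t\log(dvol/\rho^2)=O(E/\rho^2)$ with $E\le Cr_i^2/\rho$. The time integral of this is $O(r_i^2/\rho)=o(1)$. So these points carry the final volume
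$$(1+o(1))\,8\pi r_i^4\int_{-2\xi_0}^{\xi_0}p\,d\xi=(1+o(1))\,9\pi\kappa\,\xi_0^4r_i^4=(1+o(1))\frac{36\pi}{\kappa}\eps_i^2.$$
The points with $-3\xi_0\le\xi\le-2\xi_0$ reach a radius $o(r_i^{3/2})$ by time $T(g_i')$. Since $R\ge-C$, they contribute $o(r_i^4)$. By Lemma \ref{track}(b), the cross-section at $-3\xi_0$ comes to bound a cap of volume $O(r_i^6)$. By (B), the late cross-sections used here lie within $o(r_i)$ of the corresponding level sets of $x$ at radius $r_i$. This proves the volume formula.

\textbf{Step 5: The function $\eps$.} By Lemma \ref{indep} there is $v$ with $\ell^{g_*}(v)=1$. For $g$ near $g_*$, consider the segment $g+av$ with $|a|\le C\|g-g_*\|$. By Steps 3 and 4, one end lies in the open set $\{T>T_*+\delta\}$ and the other does not. At a boundary point of this set, $T$ is discontinuous by Step 2. By Corollary \ref{persist} that point belongs to $\mathcal{S}$. By \eqref{cone} it is the only point of $\mathcal{S}$ near $g_*$ on this line.

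Define $\eps(g)$ by $g-\eps(g)v\in\mathcal{S}$. Steps 2, 3 and 4, applied with this base point, give the three assertions of the theorem. By \eqref{cone},
$$\eps(g')-\eps(g)=\ell^{g_*}(g'-g)+o(\|g'-g\|)\qquad\text{as }g,g'\to g_*.$$
Every $\tilde g\in\mathcal{S}$ is critical, so the same argument applies at $\tilde g$. It gives $d\eps=\ell^{\tilde g}/\ell^{\tilde g}(v)$ along the line through $\tilde g$, and this is continuous. \qed

\section{Generic Paths}\label{paths}

We first reduce the location of a neckpinch to one parameter. Fix a countable $C^1$-dense family of arcs in $M$. Given a neckpinch point $y$, choose an arc $\Gamma$ in this family that runs through a long neck around $y$ at some time close to $T$. By (B), all later cross-sections through $y$ stay inside that neck. They separate its ends, so they meet $\Gamma$. A limit of the intersection points is a neckpinch point equivalent to $y$. We may therefore assume that neckpinch points lie on these arcs.

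A \textit{bad configuration} is a metric $g$, with its singular time, and either one marked flat point or two marked inequivalent cubic points $y_1,y_2$ on given arcs. In the two cases we put
$$\mathbf{L}=(\ell_1,\ell_2),\qquad \mathbf{L}=(\ell_1^{y_1},\ \ell_1^{y_2},\ \ell_0^{y_1}-\ell_0^{y_2}).$$
By Lemma \ref{indep}, $\mathbf{L}$ maps onto $\mathbb{R}^p$, where $p=2$ or $p=3$. There are $p-1$ marked points.

\begin{lem}\label{pair}
Let two sequences of bad configurations converge to the same bad configuration, with functional $\mathbf{L}$. Suppose corresponding marked points are at distance at most $\lambda^{0.7}$, where $\lambda=\|g'-g\|$. Then $\mathbf{L}(g'-g)=o(\lambda)$.
\end{lem}
\begin{proof}
Let $y$, $y'$ be corresponding marked points. By \eqref{onP}, lengths near $y'$ grow at most by a bounded factor under $g'$. So $d'_t(y,y')\le C\lambda^{0.7}$ while the radius is at least $\sqrt\lambda$. In particular $g'$ exists until $y$ has radius $\sqrt\lambda$.

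In the cubic case take $r_1=\sqrt\lambda$. At $(y,t_1)$, both $\T_1$ and $\T_1'$ equal $-\kappa r_1^2/2+o(r_1^2)$. The remaining lifetime of both flows is $r_1^2/2+o(r_1^2)$. By \eqref{firstorder}, $\ell_1(g'-g)=o(\lambda)$ and $\ell_0(g'-g)=T(g')-T(g)+o(\lambda)$ at each marked point.

In the flat case take $r_1=\lambda^{0.35}$. By \eqref{onP}, $\T_1$ and $\T_1'$ are $O(r_1^{2.98})=o(\lambda)$. So $\ell_1(g'-g)=o(\lambda)$. By \eqref{flat}, $a_2$ and $a_2'$ are $O(r_1^{3.98})=o(\lambda)$. The Gaussian densities that define them differ by a relative error
$$O\big(|U|+|W|+\lambda^{0.7}/r_1\big)=O(\lambda^{0.35}),$$
up to a power of $w$. Since $\T_2'=O(r_1^{1.98})=O(\lambda^{0.69})$, we obtain $\langle[\T_2]\rangle=o(\lambda)$. Now \eqref{Test} and \eqref{firstorder} give $\ell_2(g'-g)=o(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Fix a bad configuration, and tensors $v_1,\dots,v_p$ that $\mathbf{L}$ maps to the standard basis. By Lemma \ref{pair}, on a small neighbourhood of the configuration we have $|\mathbf{L}(g'-g)|\le\mu\|g'-g\|$ for all pairs as in that lemma, with $\mu$ as small as we like. Let $\mathcal{B}$ be the closure of the set of metrics occurring in this neighbourhood.

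Given a path $g_s$, consider the set of $a\in\mathbb{R}^p$ for which the path $g_s+\sum a_jv_j$ meets $\mathcal{B}$. For small $h$, assign to each such $a$ a parameter $s$ and a configuration in the neighbourhood whose metric is within $h$ of $g_s+\sum a_jv_j$. Divide $[0,1]$ into intervals of length $h$, and the arcs into intervals of length $h^{0.7}$. This gives $O(h^{-1-0.7(p-1)})=o(h^{-p})$ cells.

If $a$ and $a'$ belong to the same cell, then $|a-a'|\le Ch$. Otherwise we would have $\|g'-g\|\ge h$ and $|\mathbf{L}(g'-g)|\ge C^{-1}\|g'-g\|$, contradicting the choice of $\mu$. So the set of these $a$ has measure zero. The paths avoiding $\mathcal{B}$ are therefore dense, and they are clearly open. Countably many such neighbourhoods cover all bad configurations. This proves the first assertion.

Similarly, cover the critical metrics by countably many closed neighbourhoods inside the domains of functions $\eps$. We have $\eps(g+av)=\eps(g)+a$. By Sard's theorem for $C^1$ functions of one variable, the paths transverse to $\{\eps=0\}$ on one such neighbourhood are dense. They are also open.

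Let a path have all these properties, and let $s_*$ be as in the theorem. Then $T(g_{s_*})<\infty$. At a discontinuity this follows from lower semicontinuity. At a boundary point of the round set, $M$ is a spherical space form, so it follows from finite extinction \cite{Pe3}. The metric $g_{s_*}$ is not round, and it has no nondegenerate point by Corollary \ref{persist}. By Theorem \ref{types} and the first assertion, it is critical.
\end{proof}

\section{Appendix: Proof of Proposition \ref{diff}}

Here $o(1)$ denotes a quantity that is small when $\bar r$ is small. By (B), a point of $\PP$ stays in $\PP$ at earlier times, and its weight $w$ at those times is larger by at most a fixed factor. On $\PP$ we have $Rc=r^{-2}(P+o(1))$, with derivatives. So a covariant $l$-tensor $F$ satisfies, for any constant $a$,
\begin{equation}\label{transport}
\partial_t|F|_k\le|\partial_tF+ar^{-2}F|_k+(l-a+o(1))\,r^{-2}|F|_k.
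\end{equation}
For vector fields the same holds with $l=0$. We apply \eqref{transport} to $[e]$ with $(l,a)=(1,0)$, and to $[P]$ with $(l,a)=(2,2)$. By Lemma \ref{eqs}, these two quantities grow at most like $r^{-1-o(1)}$, apart from source terms.

We argue by continuity in $r_1$, under the assumption
\begin{equation}\label{boot}
|W|_{10}\le r^{0.9}\qquad\text{on }\PP\cap\{r_1\le r\le r_*/2\}.
\end{equation}
For small $\lambda$ it holds on any fixed range of $r_1$. Put $\bar\lambda=\lambda+|c|r_*^{-2}$.

\textbf{Claim 1}: $|W|_k\le C_k\bar\lambda(r_*/r)^{q+2}$.

\textit{Proof}: Suppose first that $\bar\lambda(r_*/r)^q$ is small. By (C) and interior estimates, $|\phi_t^*g'-g|_{k+8}\le C\lambda(r_*/r)^q$ before the time shift. The velocity of $\phi_t$ is the DeTurck vector field. By \eqref{transport}, the displacement of $\phi_t$, measured in units of $r$, obeys the same bound with one derivative fewer. The time shift contributes $C|c|/r^2$. This proves the claim in this range, at the end of which $|W|_k\le C$.

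Beyond this range, let $Y$ be the supremum of $|[e]|_k+|[P]|_k$ over a time slice of $\PP$. By \eqref{onP}, \eqref{boot}, (A) and interpolation, $U'$ and its $g'$-derivatives up to order $k+1$ are $o(1)$ at scale $r$. By the Gagliardo--Nirenberg product estimate, the source terms in \eqref{transport} are at most $o(1)(1+Y)r^{-2}$. Hence $\partial_tY\le(2Y+1)r^{-2}$, and $|W|_k\le C(r_*/r)^2$. This is sufficient, because $\bar\lambda(r_*/r)^q$ is now bounded below.

\textbf{Claim 2}: \eqref{West} holds with $\bar\lambda$ in place of $\lambda$.

\textit{Proof}: For large $L$, (B) and Laplacian comparison near $y$ show that
$$\beta=\bar\lambda\Big(\frac{r_*}r\Big)^{1.01}\Big(1+\Big(\frac{d_t(\cdot,y)}{Lr}\Big)^N\Big)\qquad\text{satisfies}\qquad\Box\beta\ge\frac{1.005}{r^2}\beta.$$
By Claim 1 and the choice of $N$, we have $|W|_k\le C\beta$ where $r\ge r_*/4$ or $w\ge r^{-\theta}/2$. This covers a neighbourhood of the parabolic boundary.

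Let $\Xi=\sup|W|/(\beta w)$, and take $k\ge2000(q+2)$. Interpolation with Claim 1 gives
\begin{equation}\label{interp}
|W|_{10}\le C(1+\Xi)(r_*/r)^{0.01}\beta w.
\end{equation}
Now subtract the equations \eqref{system} for the two flows. Apart from the linear terms displayed there, every resulting term contains a factor from $U$ or $U'$ and a factor from $W$, possibly differentiated. This includes the difference of the two heat operators. So $F=r[A]$, $F=r^2[B]$ and $F=r^{-1}\nabla[\T]$ all satisfy
$$\Box|F|\le\frac{1+o(1)}{r^2}|F|+Cr^{-2+0.8}(1+\Xi)\beta.$$
The maximum principle and interior estimates give $|F|_2\le\beta'$, where $\beta'=C(1+r_*^{0.8}\Xi)\beta$.

By the choice of $c$ we have $[\T](y,t_1)=0$. Integrate $\partial_t[\T]=\Delta[\T]+\Box[\T]$ backwards from $t_1$ at $y$, and then integrate $\nabla[\T]$ in space. This gives $r^{-2}|[\T]|\le C\beta'w$. Then \eqref{transport} gives $|[e]|+|[P]|\le C\beta'w$. So $\Xi\le C(1+r_*^{0.8}\Xi)$, and $\Xi\le C$ for small $\bar r$. The claim follows from \eqref{interp}.

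\textbf{Claim 3}: $|c|\le C\lambda r_*^2$, and \eqref{boot} holds with strict inequality.

\textit{Proof}: Fix a small $\mu$. If $r_1\ge\mu r_*$, the bound on $c$ follows from (C). Otherwise, at $r=\mu r_*$, Claim 2 gives $|[\T](y,t)|\le C\bar\lambda r_*^2\mu^{0.98}$, while (C) gives $[\T](y,t)=-(1+o(1))c+O_\mu(\lambda r_*^2)$. So $|c|\le C\lambda r_*^2$.

Since $\lambda\le r^2$, Claim 2 now gives $|W|_{10}\le Cr^{0.98}w^{N+1}$, and hence $E'\le Cr^{0.97}$. Apply Lemma \ref{growth} to $g'$, starting from the radius $r^{1-\theta}$. With interior estimates it gives $|U'|\le Cr^{0.95}$ on $\PP$, together with $g'$-derivatives. At that earlier radius the points in question have bounded $w$. Integrating \eqref{transport} from there gives $|W|_{10}\le Cr^{0.92}$. If $r^{1-\theta}>r_*/2$, the same bound follows from the smallness of $\lambda$.

This completes the continuity argument and proves \eqref{West}.

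It remains to prove \eqref{Test}. Let $f=r_*^{j-2}[\T_j]/\lambda$. By \eqref{system},
$$|\Box[\T_j]|_3\le Cr^{-j}\big(|U|_{10}+|W|_{10}\big)|W|_{10}.$$
For $j=1$ the bracket is $O(r^{0.9})$. For $j=2$ the extra hypotheses, \eqref{onP} and \eqref{West} make it $O(r^{1.8}w^{N+1})$. In both cases
$$|\Box f|_3\le Cr^{-2}(r/r_*)^{1/2}w^{2N+2}.$$
Since $\Box\nabla f=\nabla\Box f$, we can compare $|\nabla f|$ with a barrier built like $\beta$ and comparable to $r^{-1}(r/r_*)^{1/2}w^{2N+2}$. Its boundary values are controlled by \eqref{West}. Interior estimates then give
$$r|\nabla f|+r^2|\nabla^2f|+r^2|\partial_tf|\le C(r/r_*)^{1/2}w^{2N+2}.$$
Integrating from $(y,t_1)$ gives \eqref{Test}. \qed

\end{document}
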